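# A product formula for lozenge tilings of all polygons of genus zero

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lai proved a product formula for the volume generating function of lozenge tilings of a hexagon with a shamrock-shaped dent. We attach to every simply connected lattice polygon, possibly self-overlapping, a genus that depends only on which of its sides are collinear. Lai's region has genus zero. We prove an explicit product formula for *every* tileable polygon of genus zero, with a three-parameter weight that has the volume weight as a limit. As an application, Lai's eight-parameter formula extends to shamrocks with any number of leaves.

## 1. Introduction

### 1.1 Previous results

Lai [L1] extended MacMahon's box formula to a hexagon with four adjacent triangles (a *shamrock*) removed from its boundary. Product formulas for the volume generating function are also known for dented trapezoids [CLP, St], for hexagons with three bowtie dents [L2], and for hexagons with two ferns [CL].

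The most general results I know are ratio theorems. Ciucu, Lai and Rohatgi [CLR] and Byun [By] showed that certain rearrangements of holes along three lines in a hexagon change the number of tilings by an explicit product. Lai [L4] recently extended Byun's theorem to the weight $(Xq^j+Yq^{-j})/2$ on vertical lozenges, which has two essential parameters. For the hexagon itself, Borodin, Gorin and Rains [BGR] proved a product formula with elliptic weights.

Each of these theorems concerns a prescribed shape. Lai [L3, Problems 1 and 2] asked for more regions with product volume generating functions, and for a characterization of them.

### 1.2 Polygons and weights

Work in the plane $\Pi=\{x_1+x_2+x_3=0\}$. The lattice line $\ell=\{x_r=\lambda_\ell\}$, with $\lambda_\ell\in\mathbb Z$, has *direction* $r$ and *position* $\lambda_\ell$.

A *polygon* is a triangulated closed disc $R$ with a locally injective simplicial map $\pi$ to the triangular lattice, whose corners have angles $120^\circ$, $240^\circ$ or $300^\circ$. (A $60^\circ$ corner would only force a lozenge.) The polygon may touch or overlap itself.

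At each $240^\circ$ corner insert a side of length zero on the third lattice line through that corner. The directions of the sides then follow each other cyclically. So there are $d$ sides of each direction and $3d$ corners, for some $d$. Let $m_\ell$ be the number of sides on the line $\ell$, and define the **genus**
$$g(R)=\binom{d-1}{2}-\sum_\ell\binom{m_\ell}{2}.$$
Thus $g(R)=0$ if and only if $\sum m_\ell^2=d^2+2$. For Lai's region, $d=6$ and the multiplicities in the three directions are $(3,2,1)$, $(3,1,1,1)$, $(3,1,1,1)$, so $g=0$.

Label a unit triangle by the vector $n\in(\mathbb Z+\frac12)^3$ such that $|x_r-n_r|\le\frac12$ on it. The triangle is *white* if $\sum n_r=-\frac12$ and *black* if $\sum n_r=\frac12$. Let $q,\xi_1,\xi_2,\xi_3$ be indeterminates and put $\zeta_{r,k}=\xi_rq^k$. For white $n$ and a cyclic permutation $(r,s,t)$ of $(1,2,3)$, give the lozenge $\{n,n+e_t\}$ the weight
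$$\zeta_{r,n_r}-\zeta_{s,n_s}.$$
Let $W(R)$ be the sum over all tilings of the product of the lozenge weights.

Thurston's height functions [Th] apply because $R$ is a disc. There is a unique tiling with no downward flip, and every tiling $T$ arises from it by a well-defined number $\operatorname{vol}(T)$ of upward flips, each adding one cube. Put $Z_R(q)=\sum_Tq^{\operatorname{vol}(T)}$. An upward flip at a vertex $P$ multiplies the weight by
$$\prod_{r \bmod 3}\frac{q\zeta_{r,P_r}-\zeta_{r+1,P_{r+1}}}{\zeta_{r,P_r}-q\zeta_{r+1,P_{r+1}}}.\tag{1}$$
This is the most general trigonometric case of the weight of [BGR]. The limit $\xi_3\to\infty$ gives the weight of [L4], with $q^{1/2}$ in place of $q$. The limit $\xi_1\gg\xi_2\gg\xi_3$ gives $q^{\operatorname{vol}}$. In particular $W(R)\neq0$ when $R$ is tileable.

### 1.3 The main theorem

Define $G(\rho;k)$ for $k\in\mathbb Z$ by
$$G(\rho;0)=G(\rho;1)=1,\qquad G(\rho;k+1)\,G(\rho;k-1)=(1-\rho q^k)\,G(\rho;k)^2 .$$
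For $k\ge0$ this gives $G(\rho;k)=\prod_{j=1}^{k-1}(1-\rho q^j)^{k-j}$. Put $H(k)=G(1;|k|)$, which is the $q$-hyperfactorial $\mathrm H_q(|k|)$ times a power of $1-q$. For lines $\ell,\ell'$ of directions $r\le s$, put
$$[\ell,\ell']=[\ell',\ell]=\begin{cases}H(\lambda_{\ell'}-\lambda_\ell),&r=s,\\ G(\xi_s/\xi_r;\lambda_{\ell'}-\lambda_\ell),&r<s.\end{cases}$$

A *diagram* $\mathcal D$ is a finite list of lines with positive multiplicities $m_\ell$, totalling $d$ in each direction. Different entries may have the same position. The lines carrying the sides of $R$ form a diagram $\mathcal D_R$. We define $\Theta(\mathcal D)$ recursively.

If $d=1$, with lines $\ell_1,\ell_2,\ell_3$, put $\Theta(\mathcal D)=\prod_{r<s}[\ell_r,\ell_s]^{-1}$.

If $d>1$, choose in each direction $r$ a line $\ell_r$ of largest multiplicity $m_r$, and let $\lambda_r$ be its position. Put
$$c=m_1+m_2+m_3-d,\qquad \bar\lambda=\frac1d\sum_\ell m_\ell\lambda_\ell,\qquad \sigma=\lambda_1+\lambda_2+\lambda_3-\bar\lambda .$$
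Form $\mathcal D'$ by replacing each $\ell_r$ with the parallel line $\ell_r'$ of position $\lambda_r-\sigma$ and multiplicity $m_r-c$, and deleting lines of multiplicity zero. Set
$$\Theta(\mathcal D)=\Theta(\mathcal D')\left(\frac{H(\sigma)}{\prod_{r<s}[\ell_r,\ell_s]}\right)^{c}\ \prod_{\ell\ne\ell_1,\ell_2,\ell_3}\ \prod_{r=1}^3\left(\frac{[\ell,\ell_r']}{[\ell,\ell_r]}\right)^{m_\ell}.\tag{2}$$

Write $\doteq$ for equality up to a nonzero constant times a Laurent monomial in $q^{1/2},\xi_1,\xi_2,\xi_3$.

**Theorem 1.** *Let $R$ be a tileable polygon of genus zero. In the recursion started at $\mathcal D_R$, every $\sigma$ is an integer, no multiplicity becomes negative, and $d$ decreases strictly to $1$. Moreover*
$$W(R)\doteq\Theta(\mathcal D_R)\prod_{\text{corners}}[\ell,\ell'],\tag{3}$$
*where $\ell,\ell'$ carry the two sides at the corner. The volume generating function $Z_R(q)$ is exactly the product of the $H$-factors of $\Theta(\mathcal D_R)$.*

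Since $Z_R(1)$ is finite and nonzero, the powers of $1-q$ cancel, so $H$ may be replaced by $\mathrm H_q$. For a hexagon, one step of (2) gives MacMahon's formula.

### 1.4 Shamrocks with many leaves

In this subsection and in Section 7 the letters follow [L1]. Fix $p,p'\ge1$ and positive integers $m,a,z,t$, $\;c_i,x_i$ $(1\le i\le p)$ and $b_j,y_j$ $(1\le j\le p')$. Put $k=p+p'+1$ and
$$\delta_i=\sum_{u\le i}(a+c_u+x_u),\qquad \delta'_j=\sum_{u\le j}(a+b_u+y_u),$$
$$A=(k-2)a+\sum c_i+\sum b_j,\qquad S=\sum x_i+\sum y_j .$$

Take the hexagon with sides $z+A,\ S+m,\ t+A,\ z+m,\ S+A,\ t+m$, clockwise from the northwest. Place an up-pointing triangle of side $a$ on its base, at distance $\delta_p-a$ from the left end. On its apex place a down-pointing triangle of side $m$, with top left vertex $P$ and top right vertex $P'$.

On the line $PP'$ erect up-pointing triangles, the *leaves*. The base of the $i$th left leaf lies between distances $\delta_{i-1}$ and $\delta_{i-1}+c_i$ to the left of $P$. The base of the $j$th right leaf lies between distances $\delta'_{j-1}$ and $\delta'_{j-1}+b_j$ to the right of $P'$. The polygon $Q_{p,p'}$ is glued from the following pieces.

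* The *roof* is the part of the hexagon above the line $PP'$, with the leaves removed.
* The $i$th *left pocket* is a separate copy of the part of the hexagon below $PP'$, left of the two central triangles, and right of the northwest–southeast line through the point $\delta_i$ to the left of $P$. It is glued to the roof along the part of its top side to the left of the $i$th left leaf.
* The *right pockets* are defined symmetrically.

Thus $Q_{1,1}$ is Lai's region. In general $Q_{p,p'}$ has $2k+2$ parameters, and its pockets overlap in projection.

Divide a segment into consecutive intervals of lengths
$$t,\ x_p,\ a+c_p,\ \dots,\ x_2,\ a+c_2,\ x_1,\ m+a+b_1+c_1,\ y_1,\ a+b_2,\ y_2,\ \dots,\ a+b_{p'},\ y_{p'},\ z.\tag{4}$$
Let $s_1<s_2<\cdots$ be the positions of the unit segments lying in the odd-numbered intervals. Put $\psi(n)=H(n)/H(n+m)$.

**Theorem 2.** *The polygon $Q_{p,p'}$ is tileable and has genus zero, so (3) applies to it. Its volume generating function is*
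$$\prod_{i<j}\frac{1-q^{s_j-s_i}}{1-q^{j-i}}\cdot H(m)^k\,\psi(a)^{k-1}\,\frac{\psi(\delta_p-a+t)\,\psi(\delta'_{p'}-a+z)}{\psi(z+t+A-a)}\prod_{i=1}^{p}\frac{\psi(\delta_{i-1}+c_i)}{\psi(\delta_i)}\prod_{j=1}^{p'}\frac{\psi(\delta'_{j-1}+b_j)}{\psi(\delta'_j)} .$$

For $p=p'=1$, evaluating the first product by [L1, Lemma 3.3] gives the formula of [L1, Theorem 1.2] factor by factor.

### 1.5 What is new, and sources of the ideas

Three things are new:

1. a product formula under a numerical condition, with no prescribed shape;
2. the three-parameter weight, which goes beyond [L4] already for Lai's own region;
3. Theorem 2 for $p+p'>2$, even at $q=1$.

I do not prove that genus zero is necessary for a product formula, and I do not treat elliptic weights. The new volume formulas exhibited here are for self-overlapping polygons.

The degree $d$ and the genus are suggested by the curves attached to polygons by Kenyon and Okounkov [KO, O]. The recursion on diagrams is Katz's algorithm for rigid local systems [Ka]. Section 2 follows the idea of Klyachko's filtrations [Kl] and the coherent–constructible correspondence [FLTZ], with a trace argument as in [CB]. Section 3 uses discrete exponentials as in [Ke].

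Section 4 combines tau functions in the spirit of [AB] with quantum cluster mutation [FG]. Related mutations appear for $q$-Painlevé equations [BGMS] and for topological strings [HW]. Everything needed from these theories is proved below.

## 2. Three filtrations attached to a polygon

Let $V$ be a finite-dimensional complex vector space with three increasing filtrations $F^r_k$, $k\in\mathbb Z+\frac12$, each running from $0$ to $V$. For $n\in(\mathbb Z+\frac12)^3$ let $C_n$ be the Čech complex, in degrees $0,1,2$,
$$V\longrightarrow\bigoplus_rV/F^r_{n_r}\longrightarrow\bigoplus_{r<s}V/(F^r_{n_r}+F^s_{n_s}).$$
There are natural maps $C_n\to C_{n'}$ for $n\le n'$.

**Proposition 3.** *Every polygon $R$ has such a space $V$ with the following properties.*

(a) *For a unit triangle $n$, the only cohomology of $C_n$ is $H^1$, and it has the triangles of $R$ over $n$ as a basis. For white $n$, the map $H^1(C_n)\to H^1(C_{n+e_t})$ sends a triangle to its neighbour in $R$, or to $0$ if there is none.*

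(b) *For $r\ne s$, the space $V$ has a basis adapted to $F^r$ and $F^s$, indexed by the corners between sides of directions $r$ and $s$. The vector of a corner on lines $\ell,\ell'$ lies in $F^r_k$ exactly when $k>\lambda_\ell$, and in $F^s_k$ exactly when $k>\lambda_{\ell'}$. In particular $\dim V=d$.*

(c) *Let $\varepsilon_\ell$ $(\ell\in\mathcal D_R)$ be distinct numbers with $\sum m_\ell\varepsilon_\ell=0$. There are diagonalizable operators $A_1,A_2,A_3$ on $V$ with sum zero such that $A_r$ has eigenvalue $\varepsilon_\ell$ on a space $E_\ell$ of dimension $m_\ell$ for each $\ell$ of direction $r$, and $F^r_k=\bigoplus_{\lambda_\ell<k}E_\ell$.*

*Proof.* Let $B$ be the union of the closed boundary edges of $R$ that belong to black triangles. For a closed polyhedral set $S\subset\Pi$ put
$$H^i(S)=H^i(\pi^{-1}S,\;B\cap\pi^{-1}S;\;\mathbb C),\qquad V=H^1(\Pi).$$
Let $S_r=\{x_r\ge p_r\}$, with $p_r$ real.

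*Vanishing.* Let $S$ be $\Pi$, $S_r$ or $S_r\cap S_s$. It is stable under moving in the two adjacent lattice directions $e_r-e_t$ and $e_s-e_t$. At a point minimizing $x_t$ on a component of $\pi^{-1}S$, neither direction can be followed inside $R$. Such a point is a $120^\circ$ corner, or a boundary point near which $R$ is $\{x_t\ge\text{const}\}$. In both cases it lies in $B$. Hence $H^0(S)=0$.

Now let $S$ be $\emptyset$, $S_r$ or $S_r\cup S_s$. With each point, its complement contains the closed cone from that point spanned by the two opposite directions. Apply the same argument to this cone, maximizing $x_t$. It shows that every component of $R\setminus\pi^{-1}S$ meets a closed white boundary edge. Being open, the component meets $\partial R\setminus B$.

So each component of $R\setminus(B\cup\pi^{-1}S)$ is a surface with nonempty boundary, and $H^2(R,B\cup\pi^{-1}S)=0$. Therefore $V\to H^1(S)$ is onto. Taking $S=\emptyset$ gives $H^2(\Pi)=0$, so $H^2$ vanishes on all closed polyhedral sets.

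Define $F^r_k=\ker(V\to H^1(S_r))$ for $p_r\in(k-\frac12,k+\frac12]$. This does not depend on $p_r$, by deformation retraction. Put $n(p)=(\lceil p_r\rceil-\frac12)_r$. By Mayer–Vietoris, $C_{n(p)}$ is the complex
$$H^1(\Pi)\to\bigoplus H^1(S_r)\to\bigoplus H^1(S_r\cap S_s).$$

*Part (a).* If $\sum p_r\le0$, the $S_r$ cover $\Pi$ and meet in a triangle $\Delta_p$. The Mayer–Vietoris spectral sequence gives, naturally in $p$,
$$H^0(C_{n(p)})=0,\qquad H^1(C_{n(p)})\cong H^0(\Delta_p),\qquad H^2(C_{n(p)})\cong H^1(\Delta_p).$$
For $p=P\in\Pi$ the triangle is a point. So $C_{n(P)}$ has only $H^1$, with basis $\pi^{-1}(P)\setminus B$.

Next take $p=P-(\delta,\delta,\delta)$ with $\delta>0$ small, so that $n(p)=n(P)$. Naturality gives:

> $(*)$ For $P'$ near $P$, the map $H^1(C_{n(P)})\to H^1(C_{n(P')})$ sends each point over $P$ to the nearby point of $R$ over $P'$, or to $0$ if there is none.

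Taking $P$ inside a triangle or inside an edge proves (a).

*Part (b).* Let $\varphi\in\operatorname{End}V$ preserve the three filtrations. It acts on every $H^1(C_{n(P)})$. By $(*)$, its diagonal matrix entry is a locally constant function on the connected set $R\setminus B$, hence a constant $c_\varphi$. So $w_\varphi(n)=\operatorname{tr}(\varphi\mid H^1(C_n))$ satisfies $w_\varphi=c_\varphi w_{\rm id}$ at every $n(P)$.

Let $P$ be a lattice vertex and $n=n(P)$. Put $b_\varphi(n)=\operatorname{tr}(\varphi\mid V/(F^r_{n_r}+F^s_{n_s}))$. Writing $w_\varphi$ as an alternating sum of traces on the terms of the complex, we get
$$\begin{aligned}&b_\varphi(n)-b_\varphi(n+e_r)-b_\varphi(n+e_s)+b_\varphi(n+e_r+e_s)\\&\qquad=w_\varphi(n+e_r)+w_\varphi(n+e_s)-w_\varphi(n+e_r+e_s)-w_\varphi(n).\end{aligned}\tag{5}$$

Take $\varphi=\mathrm{id}$. In any basis adapted to $F^r$ and $F^s$, the left side counts the vectors that enter the two filtrations at $P_r$ and $P_s$.

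On the right, $n+e_r+e_s$ is the black triangle at $P$ between the lines of directions $r$ and $s$. Its two white neighbours at $P$ are $n+e_r$ and $n+e_s$. A vertex of $R$ over $P$ contributes the number of these white triangles present at it, minus $1$ if the black one is present, minus $1$ if the vertex is not in $B$. The table lists the contributions for the three black triangles around $P$, in cyclic order.

| triangles at the vertex | all six | wbw | bwb | bw | bwbw | bwbwb | wbwbw |
|---|---|---|---|---|---|---|---|
| contributions | 0,0,0 | 0,0,0 | 0,0,0 | 0,1,0 | 0,1,1 | 0,1,0 | 0,0,1 |

In each case the contribution is the number of corners at the vertex between sides of directions $r$ and $s$. This proves (b).

*Part (c).* Summing (5) gives $b_\varphi=c_\varphi b_{\rm id}$. Hence $\varphi$ has trace $c_\varphi m_\ell$ on $\operatorname{gr}_\ell=F^r_{\lambda_\ell+1/2}/F^r_{\lambda_\ell-1/2}$.

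Choose $A_r^0$ preserving $F^r$ and acting as $\varepsilon_\ell$ on each $\operatorname{gr}_\ell$. Let $\mathfrak n_r$ be the space of operators that strictly lower $F^r$. Under the trace form, the orthogonal complement of $\mathfrak n_1+\mathfrak n_2+\mathfrak n_3$ consists exactly of the operators $\varphi$ above. For each of them,
$$\operatorname{tr}\Big(\varphi\sum_r A_r^0\Big)=c_\varphi\sum m_\ell\varepsilon_\ell=0.$$
So we can change each $A_r^0$ by an element of $\mathfrak n_r$ to make the sum zero. The resulting operators are diagonalizable because the $\varepsilon_\ell$ are distinct. ∎

For the dilated polygon $NR$, the pair $(R,B)$ is unchanged. So the same $V$, $A_r$, $E_\ell$ serve, with positions $N\lambda_\ell$.

## 3. Tilings as an interpolation determinant

From now on $R$ is tileable. Fix an integer $\mu\ll0$, and let $\mathcal P$ be the space of polynomials in $z$ of degree less than $-3\mu$. The indices $k,k'$ below are half-integers. For $\ell$ of direction $r$ put $f_\ell=\prod_{\mu<k<\lambda_\ell}(z-\zeta_{r,k})$. Let
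$$J:V\otimes\mathcal P\longrightarrow\bigoplus_\ell E_\ell[z]/(f_\ell)$$
take the $E_\ell$-components and reduce them modulo $f_\ell$.

**Proposition 4.** *We have $\sum m_\ell\lambda_\ell=0$, so $J$ is square. In monomial bases,*
$$\det J\doteq W(R)\prod_{\text{corners}}\ \prod_{\substack{\mu<k<\lambda_\ell\\ \mu<k'<\lambda_{\ell'}}}(\zeta_{r,k}-\zeta_{s,k'}),\tag{6}$$
*where the corner lies on lines $\ell,\ell'$ of directions $r<s$.*

*Proof.* Treat the $\zeta_{r,k}$ as independent variables. It suffices to compare valuations in each localization $\mathcal O$ of their polynomial ring at a prime of height one.

For a set of unit triangles, let $\kappa$ be the weighted adjacency map from the free $\mathcal O$-module on its white triangles to that on its black triangles. For $R$ itself call this map $K$. A flip changes a matching by a 3-cycle, so $\det K=\pm W(R)\ne0$. We examine $\kappa$ on three shapes.

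(i) *The triangle $\nabla=\{n:\text{all }n_r>\mu\}$.* Send a black triangle $n$ to
$$\prod_r\prod_{\mu<k<n_r}(z-\zeta_{r,k})\in\mathcal P.$$
This kills the image of $\kappa$, since $\sum_{\rm cyc}(\zeta_{r,n_r}-\zeta_{s,n_s})(z-\zeta_{t,n_t})=0$.

Up to sign, at most one difference of two variables is a nonunit. So we may choose $t$ such that all $\zeta_{r,k}-\zeta_{s,k'}$ are units. By triangularity in $n_t$, the map $\kappa$ is injective, and its cokernel is free on the $-3\mu$ black triangles with $n_t=\mu+\frac12$. Their polynomials are independent over the residue field: evaluate at $\zeta_{r,\mu+1/2}$, divide by $z-\zeta_{r,\mu+1/2}$, and repeat. So the cokernel is $\mathcal P$.

(ii) *The trapezoid $\nabla\cap\{n_r<\lambda_\ell\}$.* By (i), the cokernel for the complementary triangle consists of the multiples of $f_\ell$ in $\mathcal P$. By the snake lemma, $\kappa$ is injective on the trapezoid, with cokernel $\mathcal O[z]/(f_\ell)$.

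(iii) *The parallelogram $\nabla\cap\{n_r<\lambda_\ell,\ n_s<\lambda_{\ell'}\}$.* Here $\kappa$ is square and triangular. Up to sign, its determinant is the factor of this corner in (6).

Now let $\mathcal C_{\rm w}$ and $\mathcal C_{\rm b}$ be the sums of $C_n\otimes\mathcal O$ over the white and the black triangles of $\nabla$. The natural maps, multiplied by the lozenge weights, give a chain map $\mathcal C_{\rm w}\to\mathcal C_{\rm b}$. By Proposition 3(b), it is a direct sum of $d$ copies of (i) in degree $0$, of $m_\ell$ copies of (ii) for each $\ell$ in degree $1$, and of one copy of (iii) for each corner in degree $2$.

So the chain map is injective. The quotient complex $\mathcal Q$ has first differential $J$ and a torsion term $\mathcal Q^2$. By Proposition 3(a) and the long exact sequence,
$$H^0(\mathcal Q)=\ker K=0,\qquad H^1(\mathcal Q)=\operatorname{coker}K,\qquad H^2(\mathcal Q)=0.$$
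Thus $J$ is injective, and the length of its cokernel is the sum of the lengths of $\operatorname{coker}K$ and $\mathcal Q^2$. Comparing ranks gives $\sum m_\ell\lambda_\ell=0$, and comparing lengths gives (6). ∎

## 4. Framed modules and their mutations

Let $\mathbb K$ be a field containing $\mathbb C(q^{1/2})$. Let $\mathcal T$ be the $\mathbb K$-algebra with basis $X^u$, $u\in\mathbb Z^2$, and product $X^uX^{u'}=q^{\langle u,u'\rangle/2}X^{u+u'}$, where $\langle\,,\rangle$ is the determinant.

Let $v\in\mathbb Z^2$ be primitive, $\theta\in\mathbb K^*$ and $m\ge0$. A *leg* with vector $v$, parameter $\theta$ and multiplicity $m$ is a $\mathcal T$-module $T$ consisting of the formal sums of elements of spaces $T[n]$, with $n\in\mathbb Z+\frac12$ bounded below. The action is termwise, and
$$\dim T[n]=m,\qquad X^v|_{T[n]}=-\theta q^n,\qquad X^uT[n]=T[n+\langle v,u\rangle].$$
It is enough to give a complete filtered module whose graded pieces have these properties. The eigenvalues $-\theta q^n$ are distinct, so they split the filtration.

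Consider a finite sum of legs $T=\bigoplus T_\ell$ with $\sum m_\ell v_\ell=0$. For an integer vector $\lambda$ put $T^{>\lambda}=\bigoplus_\ell\prod_{n>\lambda_\ell}T_\ell[n]$. A **framed module** is a submodule $\mathcal M\subset T$ such that $T=\mathcal M\oplus T^{>0}$ as vector spaces.

Choose a volume element on each $T_\ell[\frac12]$. Transport it to all $T_\ell[n]$ by powers of some $X^{u_\ell}$ with $\langle v_\ell,u_\ell\rangle=1$. For $\lambda$ with $\sum m_\ell\lambda_\ell=0$, and any $\mu\le\min(0,\lambda)$, define
$$\tau(\lambda)=\det\Big(T^{>\mu}/T^{>0}\xleftarrow{\ \sim\ }\mathcal M\cap T^{>\mu}\longrightarrow T^{>\mu}/T^{>\lambda}\Big).$$
Up to sign this does not depend on $\mu$.

Call a function of $N$ with values in an abelian group *polynomial* if one of its iterated differences is trivial. Write $f\approx f'$ if $f(N)=\pm\chi(N)f'(N)$ for a polynomial function $\chi$ with values in $\mathbb K^*/\{\pm1\}$. Comparing second differences gives, for $\rho\notin q^{\mathbb Z}$,
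$$G(\rho;Nk)\approx G(\rho^{-1};-Nk).\tag{7}$$

If $u=iu_\ell+jv_\ell$, then $X^u$ has determinant $\big(q^{ij/2}(-\theta_\ell q^n)^j\big)^{m_\ell}$ on $T_\ell[n]$. Hence $\tau(N\lambda)$ is independent, up to $\approx$, of the choice of volume elements.

**Lemma 5.** *Put $\iota(u)=(\langle v_\ell,u\rangle)_\ell$. Then $\tau(N\lambda+N\iota(u))\approx\tau(N\lambda)$.*

*Proof.* The operator $X^u$ preserves $\mathcal M$ and maps $T^{>\lambda}$ onto $T^{>\lambda+\iota(u)}$. So $\tau(\iota(u))\ne0$ and
$$\tau(\lambda+\iota(u))=\pm\,\tau(\lambda)\,\tau(\iota(u))\prod_\ell\prod_{0<n<\lambda_\ell}\det\big(X^u|_{T_\ell[n]}\big).$$
For $\lambda_\ell<0$ the inner product means the inverse of the product over $\lambda_\ell<n<0$. Taking $\lambda=N\iota(u)$ shows that $\tau(N\iota(u))$ is polynomial. Now replace $(\lambda,u)$ by $(N\lambda,Nu)$. ∎

Fix $\lambda$. Call $\gamma_\ell=(v_\ell,\theta_\ell,\lambda_\ell)$ the *datum* of the leg $\ell$. It lies in the group $\mathbb Z^2\times\mathbb K^*\times\mathbb Z$, which we write additively. For $\gamma=(0,\rho,k)$ put $G\{\gamma\}=G(\rho;Nk)$, and call $\gamma$ *nonresonant* if $\rho\notin q^{\mathbb Z}$. Write $[i]_+=\max(i,0)$.

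**Lemma 6 (mutation).** *Fix a leg, labelled $0$. Suppose that $\gamma_\ell\mp\gamma_0$ is nonresonant for every other leg with $v_\ell=\pm v_0$. Then there is a framed module with data*
$$\gamma'_0=-\gamma_0,\qquad\gamma'_\ell=\gamma_\ell+[\langle v_0,v_\ell\rangle]_+\gamma_0\quad(\ell\ne0),$$
*and multiplicities $m'_0=-m_0+\sum m_\ell[\langle v_0,v_\ell\rangle]_+$ and $m'_\ell=m_\ell$ $(\ell\neq0)$, such that*
$$\tau(N\lambda)\approx\tau'(N\lambda')\prod_{\ell\ne0,\ v_\ell=\pm v_0}G\{\gamma_\ell\mp\gamma_0\}^{\mp m_\ell}.\tag{8}$$
*In particular $m_0'\ge0$.*

*Proof.* Put $v=v_0$ and choose $w$ with $\langle v,w\rangle=1$. Set
$$X=X^v/\theta_0,\qquad Y=X^w,\qquad D=Y^{-1}(1+q^{-1/2}X).$$
Then $XD=q^{-1}DX$ and $DY=1+q^{1/2}X$.

*The old legs.* On $U=\bigoplus_{\ell\ne0}T_\ell$ the operator $D$ is invertible, by a geometric series or by nonresonance. Define a new action of $\mathcal T$ on $U$ by keeping $X^v$ and letting $X^w$ act as $D^{-1}$. Every power series $f(x)$ with constant term $1$ can be written as $\Psi(x)/\Psi(q^{\pm1}x)$ with $\Psi(0)=1$, for either sign. There are three cases.

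* If $\langle v,v_\ell\rangle<0$, then $X$ raises degrees on $T_\ell$. So $D^{-1}=(1+q^{-1/2}X)^{-1}Y$ is conjugate to $Y$ by a series $\Psi(X)$.
* If $\langle v,v_\ell\rangle>0$, then $X^{-1}$ raises degrees. So $D^{-1}=(1+q^{1/2}X^{-1})^{-1}\theta_0X^{w-v}$ is conjugate to $\theta_0X^{w-v}$ by a series $\Psi(X^{-1})$. The new action of $X^u$ is thus conjugate to the old action of $\theta_0^{\langle v,u\rangle}X^{u-\langle v,u\rangle v}$.
* If $v_\ell=\pm v$, the grading is unchanged.

In all cases $T_\ell$ becomes a leg with the stated vector and parameter, and with the same filtration. In the first two cases the conjugation is trivial on the graded pieces, so the new volume elements affect $\tau$ only up to $\approx$.

*The new leg.* Let $\mathcal M_0$ consist of the elements of $\mathcal M$ whose $T_0$-component lies in $T_0^{>0}$. It is stable under $X^{\pm1}$ and $Y$. It is also stable under $D$, because $D$ kills $T_0[\frac12]$. Projection embeds $\mathcal M_0$ in $U$, and $U=\mathcal M_0\oplus U^{>0}$.

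Applying $D$ gives $U=D\mathcal M_0\oplus DU^{>0}$. The operator $D$ shifts the filtration of $T_\ell$ by $-\langle v'_\ell,w\rangle$. Hence
$$\dim\mathcal M_0/D\mathcal M_0=\sum_{\ell\ne0}m_\ell\langle v_\ell',w\rangle=m_0'.$$
Since $DY=1+q^{1/2}X$, the operator $X$ acts as $-q^{-j-1/2}$ on $D^j\mathcal M_0/D^{j+1}\mathcal M_0$.

Put $\mathcal M'=\bigcup_jD^{-j}\mathcal M_0$ and $T_0'=\varprojlim_j\mathcal M'/D^j\mathcal M_0$. Then $T'_0$ is a leg with vector $-v$, parameter $\theta_0^{-1}$ and multiplicity $m_0'$. Also $T_0'/T_0'^{>0}=\mathcal M'/\mathcal M_0$. Together with $U=\mathcal M_0\oplus U^{>0}$, this shows that $\mathcal M'\subset T_0'\oplus U$ is a framed module.

*The determinants.* By Lemma 5, applied to both modules with $u=-\lambda_0w$, we may assume $\lambda_0=0$. Take $\mu_0=0$. Then $\tau$ and $\tau'$ are determinants of the same map, built from $\mathcal M_0\cap U^{>\mu}$. It remains to compare the volume elements on the legs with $v_\ell=\pm v$. Put $\rho=\theta_\ell\theta_0^{\mp1}$.

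If $v_\ell=v$, the transport $T_\ell[n]\to T_\ell[n+1]$ changes from $Y$ to $D^{-1}=(1-\rho q^{n+1/2})^{-1}Y$. This multiplies $\tau(N\lambda)$ by $G(\rho;N\lambda_\ell)^{m_\ell}$.

If $v_\ell=-v$, the transport changes from $Y^{-1}$ to $D=(1-\rho^{-1}q^{-n-1/2})Y^{-1}$. Up to $\approx$, this multiplies $\tau(N\lambda)$ by $G(\rho;N\lambda_\ell)^{-m_\ell}$. This proves (8). ∎

## 5. The framed module of a polygon

Lemma 6 needs nonresonance, so we introduce a formal parameter $h$. Put $O=\mathbb C(q^{1/2},\xi_1,\xi_2,\xi_3)[[h]]$, and let $\mathbb K$ be its fraction field.

Choose $\mathbb Q$-linearly independent numbers indexed by $\mathcal D_R$. Subtract a common constant to obtain numbers $\varepsilon_\ell$ with $\sum m_\ell\varepsilon_\ell=0$, and take $A_r$ from Proposition 3(c).

There are matrices $M_r$ over $\mathbb C[[h]]$ with $M_1M_2M_3=1$, each conjugate to $e^{-hA_r}$ by a matrix congruent to $1$ modulo $h$. To find them, keep $M_3=e^{-hA_3}$ and correct $M_1,M_2$ order by order. By the Baker–Campbell–Hausdorff formula, the first error term in $\log(M_1M_2)=-h(A_1+A_2)$ is $h^j$ times a Lie polynomial of degree $j\ge2$ in $A_1,A_2$. Write this as $[P_1,A_1]+[P_2,A_2]$ with Lie polynomials $P_1,P_2$. Conjugating $M_r$ by $e^{h^{j-1}P_r}$ removes it.

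Put
$$L_r(z)=1-zM_r/\zeta_{r,1/2},\qquad L=L_1L_2L_3.$$
Fix $v,w$ with $\langle v,w\rangle=1$. Let $\mathcal T$ act on $V\otimes\mathbb K(z)$ by $X^v=-z$ and $X^w=Y$, where
$$(Yf)(z)=L(z)f(z/q).$$
Let $\mathcal L=V\otimes\mathbb K[z^{\pm1}]$ and $\mathcal M=\bigcup_jY^{-j}\mathcal L$. This module has three completions.

* **The $Y$-adic completion $\varprojlim\mathcal M/Y^j\mathcal L$.** The quotient $\mathcal L/Y\mathcal L$ is filtered by the three modules $\mathcal L/L_r\mathcal L$, on which $z$ acts as $\zeta_{r,1/2}M_r^{-1}$. Their spectra are disjoint. So the completion is a sum of *line legs* $T_\ell$, with vector $v$, parameter $\xi_re^{h\varepsilon_\ell}$ and multiplicity $m_\ell$.
* **Laurent series at $z=0$.** Since $L(0)=1$, this is a leg $\alpha$ with vector $-w$, parameter $-q^{-1/2}$ and multiplicity $d$. Its positive part consists of the power series.
* **Laurent series at $z=\infty$.** Since $M_1M_2M_3=1$, the leading coefficient of $L$ is a scalar. So this is a leg $\beta$ with vector $w-3v$, parameter $-q^{1/2}/(\xi_1\xi_2\xi_3)$ and multiplicity $d$. Its positive part consists of the series vanishing at $\infty$.

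The quotient of the line legs by their positive parts is $\mathcal M/\mathcal L$. The space $\mathcal L$ maps isomorphically onto the corresponding quotient of $T_\alpha\oplus T_\beta$. Hence $\mathcal M$ is a framed module. Let $\lambda$ consist of the positions $\lambda_\ell$, together with $\lambda_\alpha=\lambda_\beta=0$. Put $W(0R)=1$.

**Proposition 7.** *For suitable volume elements and all $N\ge0$, the element $\tau(N\lambda)$ is a unit of $O$, and*
$$\tau(N\lambda)\big|_{h=0}\doteq W(NR)\prod_{\text{corners}}\frac{(1-\xi_s/\xi_r)^{N\lambda_\ell}}{G(\xi_s/\xi_r;N\lambda_{\ell'}-N\lambda_\ell)},$$
*with $\ell,\ell'$ and $r<s$ as in (6).*

*Proof.* In the definition of $\tau$, use a common cutoff $\mu\ll0$ on the line legs, and the cutoff $0$ on $\alpha$ and $\beta$. Then $\mathcal M\cap T^{>\mu}=Y^\mu(V\otimes\mathcal P)$. So $\tau(N\lambda)=I_N/I_0$, where $I_N$ is the determinant of the map from this space to $T^{>\mu}/T^{>N\lambda}$.

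These maps are defined over $O$. Indeed, the eigenvalues of $z$ belonging to different pairs $(r,k)$ remain distinct modulo $h$, and each $M_r$ is diagonalizable over $O$ with eigenspaces reducing to the $E_\ell$. Choose volume elements that reduce to fixed ones on the $E_\ell$.

At $h=0$ the matrix $L$ is a scalar. The component of $f\in\mathcal M$ in $T_\ell[\frac12]$ is then the $E_\ell$-component of $f(\zeta_{r,1/2})$. Write an element of $Y^\mu(V\otimes\mathcal P)$ as
$$p(z)\Big/\prod_s\prod_{\mu<k'<0}(1-z/\zeta_{s,k'}),\qquad p\in V\otimes\mathcal P.$$
Transporting by powers of $Y$, its coordinate in $T_\ell[k]$ is the $E_\ell$-component of
$$p(\zeta_{r,k})\Big/\prod_{s=1}^3\prod_{\mu<k'<k}(1-\zeta_{r,k}/\zeta_{s,k'}).$$

Passing from residues modulo $f_\ell$ to values multiplies $\det J$ by Vandermonde determinants. Up to monomials, these cancel the denominators with $s=r$. Distribute the other denominators over the two corners of each side.

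Consider a corner of $NR$ whose lines have directions $r<s$ and positions $i,j$. Put $\rho=\xi_s/\xi_r$. With all indices greater than $\mu$, its total factor, including the one in (6), is
$$\frac{\prod_{k<i,\ k'<j}(1-\rho q^{k'-k})}{\prod_{k'<k<i}(1-\rho q^{k'-k})\prod_{k<k'<j}(1-\rho q^{k'-k})}=\frac{(1-\rho)^{i-\mu}}{G(\rho;j-i)}.$$
So $I_N|_{h=0}$ is $W(NR)$ times the product of these factors, up to $\doteq$. For $N=0$ the same holds, since (6) is then Vandermonde's formula. Dividing proves the proposition. ∎

## 6. Proof of Theorem 1

### 6.1 Eight mutations give one step of the recursion

We carry the numbers $\varepsilon_\ell$ through the recursion by the same linear rule as the positions. Write $\bar\varepsilon$ and $\sigma(\varepsilon)$ for the analogues of $\bar\lambda$ and $\sigma$. Say that a framed module *realizes* a diagram if it has the following legs:

* line legs of multiplicities $m_\ell$, with data $\gamma_\ell=\gamma_*+(0,\xi_re^{h\varepsilon_\ell},\lambda_\ell)$ for a common $\gamma_*$ with vector $v$;
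* two legs $\alpha,\beta$ of multiplicity $d$, with $\langle v_\alpha,v\rangle=1$ and
$$\gamma_\alpha+\gamma_\beta=-3\gamma_*-(0,\ \xi_1\xi_2\xi_3e^{h\bar\varepsilon},\ \bar\lambda).$$

Section 5 realizes $\mathcal D_R$. Assume inductively that $\mathcal D$ is realized, that $\sum m_\ell^2=d^2+2$, and that the $\varepsilon_\ell$ are $\mathbb Q$-independent after a common shift.

Let $d>1$. Since $d(m_1+m_2+m_3)\ge\sum m_\ell^2>d^2$, we have $c\ge1$. Since $d^2+2<3d^2$, some line is not among the three chosen ones. Write $\gamma_r=\gamma_{\ell_r}$ and
$$\Sigma=\gamma_\alpha+\gamma_\beta+\gamma_1+\gamma_2+\gamma_3=(0,\ e^{h\sigma(\varepsilon)},\ \sigma).$$
In particular $\sigma$ is an integer.

Mutate at $\ell_1,\ell_2,\ell_3$, then at $\alpha,\beta$, then at $\ell_1,\ell_2,\ell_3$ again. Lemma 6 gives the following data, with multiplicities in brackets.

| after mutating at | other lines $\ell$ | $\ell_r$ | $\alpha$ | $\beta$ |
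|---|---|---|---|---|
| $\ell_1,\ell_2,\ell_3$ | $\gamma_\ell$ | $-\gamma_r\ \ [d-m_r]$ | $\gamma_\alpha\ \ [d]$ | $\Sigma-\gamma_\alpha\ \ [d]$ |
| $\alpha,\beta$ | $\gamma_\ell+\gamma_\alpha$ | $\Sigma-\gamma_\alpha-\gamma_r\ \ [d-m_r]$ | $-\gamma_\alpha\ \ [d-c]$ | $\gamma_\alpha-\Sigma\ \ [d-c]$ |
| $\ell_1,\ell_2,\ell_3$ | $\gamma_\ell+\gamma_\alpha$ | $\gamma_r+\gamma_\alpha-\Sigma\ \ [m_r-c]$ | $-\gamma_\alpha\ \ [d-c]$ | $\gamma_\beta+\Sigma-\gamma_\alpha\ \ [d-c]$ |

By (7) and (8), the three stages contribute the following factors, where $\ell$ runs over the unchosen lines:
$$\prod_{\ell,r}G\{\gamma_\ell-\gamma_r\}^{-m_\ell}\prod_{r<s}G\{\gamma_s-\gamma_r\}^{d-m_r-m_s},$$
$$G\{\Sigma\}^{d}\,G\{\Sigma\}^{-(d-c)},$$
$$\prod_{\ell,r}G\{\gamma_\ell-\gamma_r+\Sigma\}^{m_\ell}\prod_{r<s}G\{\gamma_s-\gamma_r\}^{m_r+m_s-d-c}.$$
Their product is
$$\left(\frac{G\{\Sigma\}}{\prod_{r<s}G\{\gamma_s-\gamma_r\}}\right)^c\ \prod_{\ell,r}\left(\frac{G\{\gamma_\ell-\gamma_r+\Sigma\}}{G\{\gamma_\ell-\gamma_r\}}\right)^{m_\ell}.\tag{9}$$

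All arguments here are nonresonant. Those involving two different directions contain a ratio $\xi_s/\xi_r$. The others have parameter $e^{hx}$, where $x$ is $\sigma(\varepsilon)$, $\varepsilon_\ell-\varepsilon_{\ell_r}$ or $\varepsilon_\ell-\varepsilon_{\ell_r}+\sigma(\varepsilon)$. These are shift-invariant rational linear forms. The coefficient of an unchosen $\varepsilon_\ell$ in them is $-m_\ell/d$, $1$ or $1-m_\ell/d$ respectively. This is nonzero, so $x\ne0$.

By Lemma 6, $m_r-c\ge0$. The new multiplicities total $d'=d-c$ in each direction, and $d'>0$ because an unchosen line exists. Direct substitution gives $\sum m_\ell'^2=d'^2+2$ and $\bar\lambda'=\bar\lambda-\sigma$, and likewise for $\bar\varepsilon'$. So the last row of the table realizes $\mathcal D'$, with $\gamma_*'=\gamma_*+\gamma_\alpha$ and with $\alpha,\beta$ exchanged. Before lines are deleted, the map $\varepsilon\mapsto\varepsilon'$ has determinant $-d'/d\ne0$, so independence persists. This completes the induction.

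When $d=1$, perform only the first stage. It contributes $\prod_{r<s}G\{\gamma_s-\gamma_r\}^{-1}$, and the only nonzero legs left are two opposite legs of multiplicity one. For such a module every admissible $\lambda$ has the form $\iota(u)$, so $\tau\approx1$ by Lemma 5.

Now use (7) to write each factor with $\rho\equiv1\pmod h$ as $G(\rho;Nk)$ with $k\ge0$. Write each other factor with $\rho\equiv\xi_s/\xi_r$ and $r<s$. For $N\ge0$ all factors are then units of $O$. At $h=0$, the product (9) becomes the factor in (2), with all positions multiplied by $N$.

Let $\Phi_N$ be the right side of (3) with all positions multiplied by $N$. By Proposition 7,
$$W(NR)\doteq\chi(N)\,\Phi_N\qquad(N\ge0)\tag{10}$$
for some polynomial function $\chi$.

### 6.2 The polynomial factor is trivial

Fix $r<s$. Write the part of $\Phi_1$ involving $\rho=\xi_s/\xi_r$ as $\prod_iG(\rho;k_i)^{e_i}$. We claim that
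$$\sum e_i=\sum e_ik_i=0.\tag{11}$$
Let $\Lambda_r$ be the sum of $m_\ell\lambda_\ell$ over the lines of direction $r$. The corners contribute $d$ and $\Lambda_s-\Lambda_r$ to the two sums. By induction, $\Theta$ contributes their negatives. This is clear for $d=1$. One step of (2) contributes $-c$ and $-c(\lambda_s-\lambda_r)-\sigma(m_s-m_r)$, while $d-d'=c$ and $\Lambda_r-\Lambda_r'=c\lambda_r+\sigma(m_r-c)$. This proves (11).

Translating $R$ by a lattice vector $P$ changes $W(R)$ by the substitution $\xi_r\mapsto\xi_rq^{P_r}$. By (11) the same is true of $\Phi_1$, because $G(\rho;k+j)/G(\rho q^j;k)$ is a geometric sequence in $k$. So we may assume that $x_2-x_1\ge2$ and $x_3-x_2\ge2$ on $\pi(R)$, and that all the $k_i$ in (11) are positive.

Every lozenge of $NR$ then has weight equal to a signed monomial times $1-(\xi_s/\xi_r)q^j$, with $r<s$ and $j\ge N$. By (1), $W(NR)\doteq W_N$, where $W_N$ is the sum over tilings of $q^{\operatorname{vol}}$ times the product of these binomials. Thus
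$$W_N\in1+q\,\mathbb Z[\xi_2/\xi_1,\ \xi_3/\xi_2,\ q],\qquad W_N\equiv Z_{NR}\pmod{q^N}.$$
Put $W_0=1$.

Each coefficient of $Z_{NR}$ is bounded as $N\to\infty$. Indeed, dilating the minimal tiling of $R$ gives a tiling of $NR$ with no downward flip, which is therefore minimal. Its number of flippable vertices does not depend on $N$. A flip changes flippability at no more than seven vertices. So the number of tilings reached by $j$ flips is bounded independently of $N$.

For $k\ge0$ we have
$$G(\rho;k)=(\rho q;q)_\infty^{k}\prod_{j\ge1}(1-\rho q^j)^{-\min(j,k)}.$$
With (11), this gives $\Phi_N=(q;q)_\infty^{NE}\,\Phi_N^*$ for some integer $E$, where each $q$-coefficient of $\Phi_N^*$ is eventually constant in $N$.

Put $\chi^*(N)=W_N/\Phi_N^*$, a power series in $q$ with constant term $1$. By (10), a sufficiently high iterated difference of $\chi^*$ is a constant times a monomial, so it equals $1$. Hence each coefficient of $\log\chi^*(N)$ is an ordinary polynomial in $N$. This polynomial is bounded and vanishes at $N=0$, so it is zero.

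Therefore $W_1=(q;q)_\infty^{-E}\,\Phi_1$. Both $W_1$ and $\Phi_1$ are rational functions, so $E=0$ and $W_1=\Phi_1$. This proves (3). Setting $\xi_2/\xi_1=\xi_3/\xi_2=0$ gives the formula for $Z_R$. ∎

## 7. Proof of Theorem 2

The roof is a disc, and each pocket is a disc glued to it along one interval. All resulting corners have angle $120^\circ$ or $300^\circ$. So $Q_{p,p'}$ is a polygon.

*Tileability.* Encode tilings as nonintersecting paths of lozenges crossing horizontal edges. In each left pocket, send every path from the base $a$ steps northeast and then $m$ steps northwest. In the $i$th pocket these paths fill the unglued part of the top side, and $x_i$ of them enter the roof. Do the mirror image on the right.

Together with the $m$ paths starting on the segment $PP'$, we now have $S+m$ paths. They start at distinct positions on the base of the trapezoid bounded by the line $PP'$ and the lines of the three upper sides of the hexagon. They can be joined disjointly to its top, which has length $S+m$, by taking all northeast steps first. No path can enter an up-pointing triangle on the line $PP'$ whose base contains no starting edge. So the paths stay in the roof.

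*Genus.* Here $d=2k$. The three lines bounding the triangle of side $m$ each have multiplicity $k$. The base has multiplicity $k-1$, and all other lines have multiplicity one. Hence
$$g=\binom{2k-1}{2}-3\binom k2-\binom{k-1}{2}=0.$$

*The formula.* Apply (2) to the three lines of multiplicity $k$. Then $c=k$ and $|\sigma|=m$. Each chosen line moves to pass through the opposite vertex of the triangle of side $m$, and is then deleted.

Record each oblique line by its intercept on the base, measured from the left vertex of the triangle of side $a$.

* The chosen $60^\circ$ line moves from $0$ to $-m$. The others are at $-m-(\delta_p-a+t)$, at $-m-(\delta_{i-1}+c_i)$, and at $\delta_j'$.
* The chosen $120^\circ$ line moves from $a$ to $a+m$. The others are at $a-\delta_i$, at $a+m+(\delta'_{j-1}+b_j)$, and at $a+m+(\delta'_{p'}-a+z)$.
* The chosen horizontal line moves from height $a+m$ to height $a$. The others are at height $0$, with multiplicity $k-1$, and at height $z+t+m+A$.

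The $H$-factors of this step are exactly the factors following the first product in Theorem 2.

Translating all lines of one direction does not change the $H$-factors of $\Theta$. Move the remaining $60^\circ$ lines $m$ units to the right. Then $\mathcal D'$ becomes the diagram of the trapezoid of height $z+t+m+A$ with base (4), from which the triangles over the odd-numbered intervals have been removed.

This is a tileable polygon with multiplicities $(k-1,1)$, $(1^k)$, $(1^k)$, so it has genus zero. By Theorem 1, the $H$-factors of $\Theta(\mathcal D')$ multiply to its volume generating function. That function is the normalized principal specialization of a Schur function, $\prod_{i<j}(1-q^{s_j-s_i})/(1-q^{j-i})$; see [CLP] and [St, §7.21]. ∎

## References

[AB] D. Arinkin, A. Borodin, *τ-function of discrete isomonodromy transformations and probability*, Compos. Math. 145 (2009).

[BGMS] M. Bershtein, P. Gavrylenko, A. Marshakov, M. Semenyakin, *Cluster reductions, mutations, and q-Painlevé equations*, arXiv:2411.00325.

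[BGR] A. Borodin, V. Gorin, E. Rains, *q-Distributions on boxed plane partitions*, arXiv:0905.0679.

[By] S. H. Byun, *Lozenge tilings of hexagons with holes on three crossing lines*, arXiv:2008.00591.

[CB] W. Crawley-Boevey, *Geometry of the moment map for representations of quivers*, Compos. Math. 126 (2001).

[CL] M. Ciucu, T. Lai, *Lozenge tilings of doubly-intruded hexagons*, J. Combin. Theory Ser. A 167 (2019).

[CLP] H. Cohn, M. Larsen, J. Propp, *The shape of a typical boxed plane partition*, New York J. Math. 4 (1998).

[CLR] M. Ciucu, T. Lai, R. Rohatgi, *Tilings of hexagons with a removed triad of bowties*, arXiv:1909.04070.

[FG] V. Fock, A. Goncharov, *Cluster ensembles, quantization and the dilogarithm*, Ann. Sci. Éc. Norm. Supér. 42 (2009).

[FLTZ] B. Fang, C.-C. M. Liu, D. Treumann, E. Zaslow, *A categorification of Morelli's theorem*, Invent. Math. 186 (2011).

[HW] *BPS invariants for generalized toric Calabi–Yau threefolds*, arXiv:2607.29451.

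[Ka] N. Katz, *Rigid Local Systems*, Princeton University Press, 1996.

[Ke] R. Kenyon, *The Laplacian and Dirac operators on critical planar graphs*, Invent. Math. 150 (2002).

[Kl] A. Klyachko, *Equivariant bundles on toral varieties*, Math. USSR-Izv. 35 (1990).

[KO] R. Kenyon, A. Okounkov, *Limit shapes and the complex Burgers equation*, Acta Math. 199 (2007).

[L1] T. Lai, *A q-enumeration of lozenge tilings of a hexagon with four adjacent triangles removed from the boundary*, arXiv:1502.01679.

[L2] T. Lai, *A q-enumeration of lozenge tilings of a hexagon with three dents*, arXiv:1502.05780.

[L3] T. Lai, *Problems in the enumeration of tilings*, arXiv:2109.01466.

[L4] T. Lai, *Snowflake q-flipping*, arXiv:2611.11406.

[O] A. Okounkov, *Noncommutative geometry of random surfaces*, arXiv:0907.2322.

[St] R. Stanley, *Enumerative Combinatorics*, vol. 2, Cambridge University Press, 1999.

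[Th] W. Thurston, *Conway's tiling groups*, Amer. Math. Monthly 97 (1990).
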